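\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Optimal global estimates and Rivi\`ere's conjecture]{Optimal global estimates for systems with antisymmetric potentials and the failure of Rivi\`ere's conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global $W^{2,1}$-estimate of Lamm and Sharp for two-dimensional systems with antisymmetric potentials with the optimal dependence on the potential. For harmonic maps of energy $E$ into any closed target it bounds the Hessian in $L^1$ by $C(\sqrt E+E)$. We then show that Rivi\`ere's conjectured $W^{2,1}$-estimate for weakly harmonic maps is false in every dimension $m\ge3$. For almost every ellipsoid in $\R^4$, and for some two-spheres $C^1$-close to the round one, there are weakly harmonic maps of arbitrarily small energy which are of class $W^{2,1}$ on no ball. For these targets every smooth map is a weak limit of weakly harmonic maps.
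\end{abstract}

\maketitle

\section{Introduction}
Let $N\subset\R^n$ be a closed submanifold and let $U\subset\R^m$ be open. A map $u\in W^{1,2}(U,N)$ is weakly harmonic if it is critical for the energy
\[
E(u)=\frac12\int_U|\D u|^2
\]
under variations in the target. Equivalently, its tension field
\[
\tau(u):=\Delta u+A(u)(\D u,\D u)
\]
vanishes in the sense of distributions, where $A$ is the second fundamental form of $N$. The map is stationary if it is also critical under variations of the domain.

The equation gives $\Delta u\in L^1$, which just fails to control $\D^2u$ in $L^1$. When $N$ is a round sphere, H\'elein's reformulation of the equation by conservation laws (see \cite{H}) and the Hardy space estimates of \cite{CLMS} close this gap. Every weakly harmonic map from $B_2\subset\R^m$ into a round sphere satisfies
\begin{equation}\label{sphere}
\|\D^2u\|_{L^1(B_1)}\le C\big(\sqrt{E(u)}+E(u)\big).
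\end{equation}
For general targets Rivi\`ere \cite{R07} wrote the equation as a system $-\Delta u=\Om\cdot\D u$ with an antisymmetric potential $\Om\in L^2$. He conjectured that weakly harmonic maps satisfy an interior $W^{2,1}$-estimate for all $m$ and $N$. In the form recorded by Lamm and Sharp \cite{LS}, the conjecture reads
\begin{equation}\label{conj}
E(u)\le\Lambda\quad\Longrightarrow\quad\|\D^2u\|_{L^1(B_1)}\le C(m,N,\Lambda).
\end{equation}
The arXiv version of \cite{R07} states it for maps of small energy.

Lamm and Sharp proved \eqref{conj} for $m=2$. Their main theorem applies to all solutions of $-\Delta u=\Om\cdot\D u+f$ with suitably controlled Hopf differential, and it builds on the neck estimates of Laurain and Rivi\`ere \cite{LR}. The proof is a bubbling argument by contradiction, so it gives no information on the constant.

For $m\ge3$ the work on \eqref{conj} has concentrated on stationary maps, for which the estimate implies the energy identity \cite{LinR}. Naber and Valtorta \cite{NV} proved the energy identity directly. Very recently \eqref{conj} was established for stationary maps by Dai, Wang and Wang \cite{DWW} and in \cite{Hess}. This leaves two questions: how does the constant depend on the energy, and is stationarity needed?

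We answer the first question for $m=2$. The estimate of Lamm and Sharp holds with a constant which is linear in $\|\Om\|_{L^2}$, and this is optimal. In particular \eqref{sphere} holds for every closed target. The proof is direct and uses no bubbling analysis. As in \cite{LR,LS}, on annuli the angular derivative is estimated from the equation and the radial derivative from the Hopf differential. The new ingredient is a weighted inequality for the distance to an arbitrary finite set, with sharp dependence on the number of points. Weighting by a regularity scale is familiar from \cite{CN}, and our count of scales is of the kind used for well-separated pair decompositions \cite{CK}.

Our second result is that \eqref{conj} is false for weakly harmonic maps in every dimension $m\ge3$, even for small energy. The target can be an ellipsoid arbitrarily close to the round $S^3$. The same construction shows that a weak $W^{1,2}$-limit of weakly harmonic maps need not be weakly harmonic. Such limits are known to be weakly harmonic for round spheres, for $m=2$ (see \cite{FMS,R07}), and for stationary maps (see \cite{Lin}). We know of no earlier example in which this fails.

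The construction starts from a harmonic two-sphere attached to a geodesic neck. Such necks are ruled out for exact solutions on surfaces, but they occur for approximate solutions, as in the examples of \cite{P,LR}. Under a condition on Jacobi fields, the tension needed to attach the neck is smaller in $L^1$ than the flux carried by the neck. For $m\ge3$ we bend this configuration around a small $(m-2)$-sphere. From far away it then looks like a point charge, and many such charges cancel a fixed proportion of the tension field of any smooth map. The charges have the critical size found by Cioranescu and Murat \cite{CM} for perforated domains. The iteration and the concluding Baire argument follow the general pattern of convex integration \cite{Nash,DS}. Wild weakly harmonic maps were first obtained by Rivi\`ere \cite{R95}, who inserted dipoles to produce everywhere discontinuous maps into $S^2$; those maps still satisfy \eqref{sphere}. Nonconstant weakly harmonic maps with constant trace were recently constructed by Ziener \cite{Z}.

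Section 2 contains the statements and Section 3 the supporting results. The two-dimensional estimates are proved in Section 4. In Section 5 we construct weakly harmonic maps into targets satisfying a general condition, and in Section 6 we verify this condition for ellipsoids and two-spheres.

\section{Results}
For a map $u$ on a planar domain let $\phi=|u_x|^2-|u_y|^2-2i\la u_x,u_y\ra$ be its Hopf differential. We write $L^{2,1}$ and $L^{2,\infty}$ for the usual Lorentz spaces. As in \cite{ST}, $\|f\|_{L\log L(B_1)}=\int_0^{|B_1|}f^*(t)\log(2+1/t)\,dt$, where $f^*$ is the decreasing rearrangement of $|f|$. Our first theorem is the optimal form of \cite[Theorem 2.1]{LS}.

\begin{theorem}\label{main}
Let $B_1\subset\R^2$, and suppose that $u\in W^{1,2}(B_1,\R^n)$, $\Om\in L^2(B_1,so(n)\otimes\bigwedge^1\R^2)$ and $f\in L\log L(B_1,\R^n)$ satisfy
\begin{equation}\label{system}
-\Delta u=\Om\cdot\D u+f.
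\end{equation}
For every compact $K\subset B_1$ there is a constant $C$, depending only on $n$ and $K$, such that
\begin{multline}\label{mainest}
\|\D^2u\|_{L^1(K)}+\|\D u\|_{L^{2,1}(K)}\\
\le C\big(1+\|\Om\|_{L^2}\big)\big(\|\D u\|_{L^2}+\||\phi|^{1/2}\|_{L^{2,1}}\big)+C\|f\|_{L\log L},
\end{multline}
where the norms on the right are taken over $B_1$.
\end{theorem}

\begin{cor}\label{cor}
If in addition $f$ and $g:=-\Om\cdot\D^\perp u$ belong to $L^2(B_1)$, where $\D^\perp=(-\partial_y,\partial_x)$, then
\[
\|\D^2u\|_{L^1(K)}+\|\D u\|_{L^{2,1}(K)}\le C\big(1+\|\Om\|_{L^2}\big)\big(\|\D u\|_{L^2}+\|f\|_{L^2}+\|g\|_{L^2}\big).
\]
In particular, every weakly harmonic map from $B_1\subset\R^2$ into a closed $C^2$ submanifold $N\subset\R^n$ satisfies
\begin{equation}\label{harm}
\|\D^2u\|_{L^1(K)}+\|\D u\|_{L^{2,1}(K)}\le C(N,K)\big(\sqrt{E(u)}+E(u)\big).
\end{equation}
\end{cor}

\begin{remark}
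\begin{itemize}
\item[1)] The growth in $\|\Om\|_{L^2}$ cannot be improved. Let $u_k:B_1\to S^2$ be the harmonic map given by $(4z)^k$ in stereographic coordinates. Then $\phi=0$ and $\|\Om\|_{L^2}+\|\D u_k\|_{L^2}\le C\sqrt k$, while $\|\Delta u_k\|_{L^1(B_{1/2})}\ge4\pi k$. Thus the term $E(u)$ in \eqref{harm} is needed. Composing a geodesic with a small quadratic harmonic polynomial shows that $\sqrt{E(u)}$ is needed too.
\item[2)] Since $|\phi|^{1/2}\le|\D u|$, a local $L^{2,1}$-bound for $|\phi|^{1/2}$ is necessary for the conclusion. By scaling and covering, the norms on the right of \eqref{mainest} may be taken over any fixed neighbourhood of $K$.
\item[3)] The question from \cite{LS} of replacing $L\log L$ by a local Hardy space is studied in \cite{KQS}. We do not address it.
\end{itemize}
\end{remark}

In the remaining statements $N$ is a smooth closed manifold, isometrically embedded in some $\R^n$.

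\begin{theorem}\label{counter}
Let $m\ge3$ and let $N$ be one of the following.
\begin{itemize}
\item[(a)] The ellipsoid $\{x\in\R^4:\sum_i\lambda_ix_i^2=1\}$, where $\lambda\in(0,\infty)^4$ lies outside a certain closed set of measure zero. All $\lambda$ with pairwise distinct entries sufficiently close to $1$ are allowed.
\item[(b)] A two-sphere on which every geodesic ray meets the set where the Gauss curvature is negative. There are real analytic metrics with this property arbitrarily $C^1$-close to the round one.
\end{itemize}
Then for every $\eps>0$ there is a weakly harmonic map $u:B_2^m\to N$ with constant boundary values and $E(u)<\eps$ such that
\[
u\notin W^{2,1}(B)\quad\text{for every ball }B\subset B_2^m.
\]
Moreover, every smooth map $\overline{B_2^m}\to N$ is the weak $W^{1,2}$-limit of weakly harmonic maps with the same boundary values.
\end{theorem}

We deduce this from a general result. A Jacobi field along a harmonic map $v$ is a smooth section of $v^*TN$ in the kernel of the linearised tension field. Consider the following condition on $N$.
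\begin{itemize}
\item[(F)] For every unit speed geodesic $\gamma:\R\to N$ there are $T>0$, a harmonic map $v:S^2\to N$ and a point $o\in S^2$ with $v(o)=\gamma(T)$, such that no Jacobi field $X$ along $v$ satisfies both $\sup|X|\le1$ and $X(o)=\gamma'(T)$.
\end{itemize}

\begin{theorem}\label{flex}
Let $m\ge3$, let $N$ satisfy {\rm(F)} and let $U\subset\R^m$ be bounded and open. For every $u_0\in C^\infty(\overline U,N)$ and $\eps>0$ there is a weakly harmonic map $u\in W^{1,2}(U,N)$ with $u-u_0\in W^{1,2}_0(U,\R^n)$,
\[
\|u-u_0\|_{L^2(U)}<\eps,\qquad\|\D(u-u_0)\|_{L^2(U)}^2\le C(m,N)\|\tau(u_0)\|_{L^1(U)}+\eps,
\]
and $u\notin W^{2,1}(B)$ for every ball $B\subset U$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[1)] The failure of \eqref{conj} passes to every target which contains one of the above as a totally geodesic submanifold. This covers almost every ellipsoid in $\R^n$, $n\ge4$. It also covers a suitable metric on every closed manifold of dimension at least three: take a product metric near a small embedded two-sphere of type (b).
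\item[2)] Condition (F) fails if $N$ has a nonzero Killing field $X$. Indeed, if $\max|X|=1$, the orbit through a maximum point is a unit speed geodesic, and $X\circ v$ is always a Jacobi field. This is consistent with \eqref{sphere}.
\item[3)] Our maps are not stationary, so they do not conflict with \cite{DWW,Hess}. We do not know whether \eqref{sphere} holds for stationary maps into all closed targets when $m\ge3$. Nor do we determine all targets for which \eqref{conj} holds.
\end{itemize}
\end{remark}

\section{Supporting results}
\subsection{Weighted estimates involving the Hopf differential}
This subsection takes place in $\R^2$ and makes no use of antisymmetry.

\begin{lemma}\label{neck}
Let $0<2r\le R$, $A=B_R\sm B_r$ and $A^*=B_{2R}\sm B_{r/2}$. If $u\in W^{1,2}(A^*,\R^n)$ and $\Delta u\in L^1(A^*)$, then
\[
\int_A\frac{|\D u|}{|x|}\le C\big(\|\Delta u\|_{L^1(A^*)}+\|\D u\|_{L^2(A^*)}\big)+\int_A\frac{|\phi|^{1/2}}{|x|}
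\]
with $C$ independent of $r$ and $R$.
\end{lemma}
\begin{proof}
In polar coordinates $|u_\rho|^2-\rho^{-2}|u_\theta|^2=\operatorname{Re}(e^{2i\theta}\phi)$. Hence, as in \cite[Proposition 3.1]{LS}, $|\D u|\le|\phi|^{1/2}+2|u_\theta|/|x|$. It remains to bound $\int_A|u_\theta|/|x|^2$.

On each of $B_r\sm B_{r/2}$ and $B_{2R}\sm B_R$, use a cut-off function to interpolate between $u$ and its mean value there. This gives a map $\tilde u$ on $\R^2$ which equals $u$ on $A$ and is constant on each component of the complement of $A^*$. By Poincar\'e's inequality,
\[
\|\Delta\tilde u\|_{L^1(\R^2)}\le\|\Delta u\|_{L^1(A^*)}+C\|\D u\|_{L^2(A^*)}.
\]
Up to a constant, $\tilde u$ is the logarithmic potential of $\Delta\tilde u$, so
\[
\tilde u_\theta(x)=\frac1{2\pi}\int\frac{x^\perp\cdot(x-y)}{|x-y|^2}\,\Delta\tilde u(y)\,dy.
\]
We have $|x^\perp\cdot(x-y)|\le|x|\min\{|y|,|x-y|\}$. The integral
\[
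\int_{\R^2}\frac{\min\{|y|,|x-y|\}}{|x|\,|x-y|^2}\,dx
\]
is finite, and by scaling it does not depend on $y\ne0$. Fubini's theorem gives $\int|\tilde u_\theta|/|x|^2\le C\|\Delta\tilde u\|_{L^1}$.
\end{proof}

\begin{prop}\label{weighted}
Let $P\subset\R^2$ be finite and nonempty, and let $d=\dist(\cdot,P)$. If $u\in W^{1,2}(\R^2,\R^n)$ and $\Delta u\in L^1(\R^2)$, then
\[
\int_{\R^2}\frac{|\D u|}{d}\le C\Big(\|\Delta u\|_{L^1}+\sqrt{\#P}\,\|\D u\|_{L^2}+\int_{\R^2}\frac{|\phi|^{1/2}}{d}\Big)
\]
with $C$ independent of $P$.
\end{prop}
\begin{proof}
Choose sets $P_{k+1}\subset P_k\subset P$, $k\in\mathbb Z$, such that $P_k$ is a maximal subset of $P$ with mutual distances at least $2^k$. To do so, start with one fixed point for all large $k$ and enlarge the set as $k$ decreases. Every point of $P$ has distance less than $2^k$ from $P_k$. For $y\in P_k$ put
\[
A_{y,k}=\{2^k\le|x-y|<2^{k+2}\},\qquad A^*_{y,k}=\{2^{k-1}\le|x-y|<2^{k+3}\}.
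\]
Then the set $D_k=\{2^k\le d<2^{k+1}\}$ is covered by the $A_{y,k}$ with $y\in P_k$. For fixed $k$ the sets $A^*_{y,k}$ have bounded overlap. Call a pair $(y,k)$ with $y\in P_k$ \emph{crowded} if some $y'\in P$ satisfies $2^{k-2}\le|y'-y|\le2^{k+4}$.

There are at most $C\#P$ crowded pairs. Indeed, given such a pair, choose $y''\in P_{k-2}$ with $|y''-y'|<2^{k-2}$. Then $0<|y''-y|<2^{k+5}$, so one of $y,y''$ lies in $P_{k-2}\sm P_{k+5}$. Each point of $P$ belongs to this set for at most seven values of $k$, and it is within $2^{k+5}$ of a bounded number of points of $P_k$. This proves the claim. The sets $A_{y,k}\cap D_k$ have bounded overlap, so the Cauchy--Schwarz inequality gives
\[
\sum_{(y,k)\text{ crowded}}\int_{A_{y,k}\cap D_k}\frac{|\D u|}{d}\le C\sum_{(y,k)\text{ crowded}}\|\D u\|_{L^2(A_{y,k}\cap D_k)}\le C\sqrt{\#P}\,\|\D u\|_{L^2}.
\]

If $(y,k)$ is not crowded, then $2^{k-2}\le d\le2^{k+3}$ on $A^*_{y,k}$. Hence the sets $A^*_{y,k}$, taken over all such pairs, have bounded overlap, and $d$ is comparable to $|x-y|$ on each of them. For each $y\in P$, split the integers $k$ for which $y\in P_k$ and $(y,k)$ is not crowded into maximal intervals $I$. The total number of intervals is at most $\#P$ plus the number of crowded pairs, hence at most $C\#P$.

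Let $A_I$ and $A_I^*$ be the unions of $A_{y,k}$ and $A^*_{y,k}$ over $k\in I$. Lemma \ref{neck}, centred at $y$, gives
\[
\int_{A_I}\frac{|\D u|}{d}\le C\Big(\|\Delta u\|_{L^1(A_I^*)}+\|\D u\|_{L^2(A_I^*)}+\int_{A_I}\frac{|\phi|^{1/2}}{d}\Big).
\]
For infinite $I$ we obtain this by exhaustion. Summing over all intervals, and using the bounded overlap and the Cauchy--Schwarz inequality again, completes the proof.
\end{proof}

\subsection{Superposition of maps}
Let $N\subset\R^n$ be smooth and closed. Fix $\Pi\in C_c^\infty(\R^n,\R^n)$ which equals the nearest point projection on a neighbourhood $\mathcal N$ of $N$. For $p\in N$, the map $\pi_p=d\Pi(p)$ is the orthogonal projection onto $T_pN$, and $\tau(u)=\pi_u\Delta u$ for smooth $N$-valued $u$. For any smooth $\R^n$-valued map $F$ set
\[
\T F=\alpha(F)\Delta F+\beta(F)(\D F,\D F),\qquad Q(F)=|\Delta F|+|\D F|^2,
\]
where $\alpha(y)=d\Pi(\Pi(y))\,d\Pi(y)$ and $\beta(y)=d\Pi(\Pi(y))\,d^2\Pi(y)$. If $F$ takes values in $\mathcal N$, then $\T F=\tau(\Pi\circ F)$.

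The coefficients $\alpha$ and $\beta$ are bounded and Lipschitz. Expand $\T(F+G)$ into the terms with derivatives of $F$ only, those with derivatives of $G$ only, and the mixed term. This gives, for any constant $p\in\R^n$,
\begin{align}
|\T(F+G)-\T F|&\le C\big(|G|\,Q(F)+Q(G)+|\D F||\D G|\big),\label{cont}\\
|\T(F+G)-\T F-\T(p+G)|&\le C\big(|G|\,Q(F)+|F-p|\,Q(G)+|\D F||\D G|\big).\label{super}
\end{align}

\subsection{Jacobi fields with logarithmic growth}
Identify $S^2$ with $\C\cup\{\infty\}$ and let $v:S^2\to N$ be harmonic. Since $v$ is smooth in the coordinate $1/y$,
\begin{equation}\label{decay}
|\D^j(v-v(\infty))(y)|\le C(1+|y|)^{-1-j},\quad j=0,1,2,\qquad Q(v)\le C(1+|y|)^{-4}.
\end{equation}
Let $JX=\Delta^vX+\sum_iR(X,\partial_iv)\partial_iv$ be the Jacobi operator of $v$ for the flat metric on $\C$. It is formally self-adjoint and conformally covariant. For every smooth $Y:\C\to\R^n$,
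\begin{equation}\label{lin}
\frac{d}{dq}\Big|_{q=0}\T(v+qY)=J(\pi_vY).
\end{equation}
Fix $\ell\in C^\infty(\C)$ with $\ell(y)=-\frac1{2\pi}\log|y|$ for $|y|\ge1$.

\begin{lemma}\label{jacobi}
Let $b\in T_{v(\infty)}N$ be a unit vector. Suppose that no Jacobi field $X$ along $v$ satisfies $\sup|X|\le1$ and $X(\infty)=b$. Then there is $Z\in C_c^\infty(\C,v^*TN)$ with
\[
\|J(\ell\,\pi_vb+Z)\|_{L^1(\C)}<1.
\]
\end{lemma}
\begin{proof}
Put $X_0=\ell\,\pi_vb$. By \eqref{decay}, $JX_0=O(|y|^{-3})$, so $JX_0\in L^1$. By the Hahn--Banach theorem, the infimum of $\|JX_0+JZ\|_{L^1}$ over all $Z$ equals $\int_\C\la JX_0,X\ra$ for some measurable section $X$ with $|X|\le1$ and $JX=0$ weakly on $\C$. By elliptic regularity $X$ is smooth on $\C$.

In the coordinate $1/y$, $X$ is a bounded solution on a punctured disc of a system $\Delta X=B_1\cdot\D X+B_0X$ whose coefficients are smooth on the whole disc. Testing with $\chi^2X$ for logarithmic cut-offs $\chi$ shows that $\D X\in L^2$. As points have zero capacity, $X$ is a weak solution across the puncture. Thus $X$ is a Jacobi field on $S^2$, and $\D X=O(|y|^{-2})$. Green's formula gives
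\[
\int_\C\la JX_0,X\ra=\lim_{R\to\infty}\int_{|y|=R}\big(\la\D_\nu X_0,X\ra-\la X_0,\D_\nu X\ra\big)=-\la b,X(\infty)\ra.
\]
This is at most $1$. Equality would give $-X(\infty)=b$, which is excluded.
\end{proof}

\subsection{A potential for a sphere of codimension two}
Let $m\ge3$, and let $\Gamma=c_m|x|^{2-m}$ satisfy $-\Delta\Gamma=\delta_0$. We write $h=O_2(|x|^{1-m})$ if $|\D^jh|\le C|x|^{1-m-j}$ for $j=0,1,2$ and large $|x|$. For $x=(x',x_m)\in\R^{m-1}\times\R$ put
\[
z=|x'|-1+ix_m,\qquad S=\{z=0\},\qquad\sigma=\mathcal H^{m-2}(S).
\]
For functions of $z$ on the tube $\{|z|<1/2\}$ we have
\begin{equation}\label{tube}
\Delta=\Delta_z+\frac{m-2}{|x'|}\,\partial_{\operatorname{Re}z},\qquad\int h\,dx=\sigma\int h\,(1+\operatorname{Re}z)^{m-2}\,dA(z).
\end{equation}

\begin{lemma}\label{potential}
For every $\eps\in(0,1/4)$ there are $H\in C^\infty(\R^m\sm S)$, $c_0\in\R$ and $r_0\in(0,\eps)$ such that
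\[
H=c_0-\frac1{2\pi}\log|z|\ \text{ for }|z|\le r_0,\qquad H-\sigma\Gamma=O_2(|x|^{1-m}),\qquad\int_{\R^m\sm S}|\Delta H|<\eps.
\]
\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(\{|z|<1/2\})$ equal to $1$ near $0$. Let $H_1=-\frac1{2\pi}\chi(z)\log|z|$, and let $e$ be its Laplacian on $\R^m\sm S$. By \eqref{tube}, $|e|\le C/|z|$, so $e\in L^1$. The divergence theorem gives $\int e=\sigma$.

Let $\tilde e$ be a radial mollification of $e$ with $\|e-\tilde e\|_{L^1}<\eps/2$, and put $H_2=\Gamma*\tilde e$. Then $H_2$ is smooth and $H_2-\sigma\Gamma=O_2(|x|^{1-m})$. By rotational symmetry $H_2$ has a constant value $c_0$ on $S$. Set
\[
H=H_1+H_2-\chi(z/s)(H_2-c_0).
\]
The Laplacian of the last term is $O(1/s)$ and is supported in a set of measure $O(s^2)$. So $H$ has the stated properties if first $s$ and then $r_0$ are chosen small.
\end{proof}

\section{Proof of the global estimates}
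We use the following local results.

\begin{theorem}[Sharp--Topping {\cite[Theorems 1.6 and 1.1]{ST}}]\label{st}
There are $\eta>0$ and $C<\infty$, depending only on $n$, such that every solution $u\in W^{1,2}(B_1,\R^n)$ of \eqref{system} with $\|\Om\|_{L^2(B_1)}\le\eta$ satisfies
\[
\|u\|_{W^{2,1}(B_{1/2})}\le C\big(\|u\|_{L^1(B_1)}+\|f\|_{L\log L(B_1)}\big).
\]
If $f\in L^p$ with $1<p<2$, then $u\in W^{2,p}_{loc}(B_1)$ without any smallness of $\Om$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling and covering we may take $K=\overline B_{1/2}$. Since $W^{1,1}(B_{1/2})$ embeds into $L^{2,1}(B_{1/2})$ (see \cite{H}), it suffices to estimate $\D^2u$. Theorem \ref{st} on small balls shows that $u\in W^{2,1}_{loc}(B_1)$.

Extend $f$ by zero and let $Mf$ be its Hardy--Littlewood maximal function. By \cite{Stein}, $\|Mf\|_{L^1(B_1)}$ is comparable to $\|f\|_{L\log L(B_1)}$. Rescale Theorem \ref{st}, subtract the mean of $u$ and use Poincar\'e's inequality. We find that
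\begin{equation}\label{local}
\int_{B_{s/2}(x)}|\D^2u|\le C\int_{B_s(x)}\Big(\frac{|\D u|}{s}+Mf\Big)
\end{equation}
whenever $B_s(x)\subset B_1$ and $\|\Om\|_{L^2(B_s(x))}\le\eta$.

For $x\in K$ let $r(x)$ be the largest $r\le1/4$ with $\|\Om\|_{L^2(B_r(x))}\le\eta$. This function is positive and $1$-Lipschitz. We select points of $K$ successively, each time minimising $r(x)$ among the points whose open ball $B_{r(x)}(x)$ is disjoint from the balls already selected. The process ends with a finite set $P$. The selected balls are disjoint, and each of them has radius $1/4$ or carries $\int|\Om|^2=\eta^2$. Hence
\begin{equation}\label{count}
\#P\le C\big(1+\|\Om\|_{L^2}^2\big).
\end{equation}
For $x\in K$, the first selected ball which meets $B_{r(x)}(x)$ has radius at most $r(x)$. Therefore $d:=\dist(\cdot,P)$ satisfies $d\le2r$ on $K$.

By Vitali's lemma there are points $x_j\in K\sm P$ such that the balls $B_{d(x_j)/20}(x_j)$ are disjoint and the balls $B_{d(x_j)/4}(x_j)$ cover $K\sm P$. On $B_{d(x_j)/2}(x_j)$ the function $d$ is comparable to $d(x_j)$, so these larger balls have bounded overlap. They lie in $B_{3/4}$, and \eqref{local} applies to each of them. Summing over $j$ gives
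\begin{equation}\label{whitney}
\int_K|\D^2u|\le C\int_{B_{3/4}}\frac{|\D u|}{d}+C\|f\|_{L\log L}.
\end{equation}

Let $\bar u$ be the mean of $u$ on $B_1$, and let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{3/4}$. We apply Proposition \ref{weighted} to $\tilde u=\chi(u-\bar u)$. By \eqref{system} and Poincar\'e's inequality,
\[
\|\D\tilde u\|_{L^2}\le C\|\D u\|_{L^2},\qquad\|\Delta\tilde u\|_{L^1}\le C\big(1+\|\Om\|_{L^2}\big)\|\D u\|_{L^2}+C\|f\|_{L^1}.
\]
The Hopf differential $\tilde\phi$ of $\tilde u$ equals $\phi$ on $B_{3/4}$. Outside $B_{3/4}$ we have $d\ge1/4$ and $|\tilde\phi|^{1/2}\le|\D\tilde u|$. Moreover $|\{d<s\}|\le\pi s^2\#P$ for all $s$, so $\|1/d\|_{L^{2,\infty}}\le C\sqrt{\#P}$. By the duality of Lorentz spaces,
\[
\int_{\R^2}\frac{|\tilde\phi|^{1/2}}{d}\le C\sqrt{\#P}\,\||\phi|^{1/2}\|_{L^{2,1}}+C\|\D u\|_{L^2}.
\]
Now \eqref{mainest} follows from Proposition \ref{weighted}, \eqref{count} and \eqref{whitney}.
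\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We bound $\phi$ as in \cite[Proposition 4.2]{LS}. By Theorem \ref{st}, $u\in W^{2,p}_{loc}$ for all $p<2$, which justifies the identity $\partial_{\bar z}\phi=2\la\Delta u,u_z\ra$. Antisymmetry gives
\[
\la\Om\cdot\D u,u_x\ra=\la g,u_y\ra,\qquad\la\Om\cdot\D u,u_y\ra=-\la g,u_x\ra.
\]
Hence $|\partial_{\bar z}\phi|\le C(|f|+|g|)|\D u|$. Fix $R<1$ with $K\subset B_R$. The Cauchy--Pompeiu formula gives $\|\phi\|_{L^{3/2}(B_R)}\le C(\|\phi\|_{L^1}+\|\partial_{\bar z}\phi\|_{L^1})$, and so
\[
\||\phi|^{1/2}\|_{L^{2,1}(B_R)}\le C\||\phi|^{1/2}\|_{L^3(B_R)}\le C\big(\|\D u\|_{L^2}+\|f\|_{L^2}+\|g\|_{L^2}\big).
\]
The first claim follows from Theorem \ref{main} on $B_R$. A weakly harmonic map solves \eqref{system} with $f=g=0$ and $|\Om|\le C(N)|\D u|$, by \cite[Lemma 4.3]{LS}. This gives \eqref{harm}.
\end{proof}

\section{Construction of weakly harmonic maps}
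Throughout this section $m\ge3$ and $N$ satisfies (F). A \emph{block with charge} $a\in T_pN$ is a map $w\in C^\infty(\R^m,N)$ with
\[
w-p-\Gamma a=O_2(|x|^{1-m}).
\]
Every block satisfies $Q(w)\in L^1$, $|w-p|\le C_w|x|^{2-m}$ and $|\D w|\le C_w|x|^{1-m}$. Replacing $w$ by $w(\cdot/\rho)$ multiplies the charge, $\|\tau(w)\|_{L^1}$ and $\|\D w\|_{L^2}^2$ by $\rho^{m-2}$. Since $4-2m\le1-m$, terms which are quadratic in $\Gamma$ are $O_2(|x|^{1-m})$.

The key fact is that a block can have less total tension than charge.

\begin{prop}\label{blocks}
There are $\theta\in(0,1)$ and $\Lambda<\infty$, depending only on $m$ and $N$, such that every $a\in TN$ is the charge of a block $w$ with
\[
\|\tau(w)\|_{L^1(\R^m)}\le\theta|a|,\qquad\|\D w\|_{L^2(\R^m)}^2\le\Lambda|a|.
\]
\end{prop}
\begin{proof}
By scaling it suffices to treat unit vectors $a\in T_{p_0}N$. Let $\gamma$ be the geodesic with $\gamma(0)=p_0$ and $\gamma'(0)=a$. Take $T$, $v$ and $o$ from (F). After a rotation we may assume $o=\infty$. Write $p=\gamma(T)$ and $b=\gamma'(T)$. Let $Z$ be given by Lemma \ref{jacobi}, and put
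\[
\vartheta=\|J(\ell\,\pi_vb+Z)\|_{L^1(\C)}<1.
\]

\emph{Step 1: a sphere with a neck.} For small $q>0$ define $F_q:\C\to\R^n$ by
\[
F_q=v+\gamma(T+q\ell)-p+qZ.
\]
By \eqref{decay}, $\dist(F_q,N)\le\min\{|v-p|,q|\ell|\}+q|Z|$ tends to zero uniformly as $q\to0$, and
\begin{equation}\label{gradF}
|\D F_q|\le C(1+|y|)^{-2}+Cq(1+|y|)^{-1}.
\end{equation}
We have $F_0=v$ and $\partial_qF_q|_{q=0}=\ell b+Z$. By \eqref{lin}, $q^{-1}\T F_q\to J(\ell\,\pi_vb+Z)$ locally uniformly.

Outside a fixed disc, $Z$ vanishes and $c=\gamma(T+q\ell)$ is a harmonic map. There it satisfies $|c-p|\le q|\ell|$, $|\D c|\le q/|y|$ and $Q(c)\le Cq^2/|y|^2$. Apply \eqref{super} with $F=v$ and $G=c-p$. Outside that disc we obtain
\[
|\T F_q|\le C\big(q|y|^{-4}\log|y|+q^2|y|^{-3}+q|y|^{-3}\big)\le Cq|y|^{-3}.
\]
Dominated convergence now gives
\begin{equation}\label{profile}
\|\T F_q\|_{L^1(\C)}=q\vartheta+o(q).
\end{equation}

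\emph{Step 2: bending around $S$.} Fix a small $\eps$, and take $H$, $c_0$, $r_0$ from Lemma \ref{potential}. In this step $C$ is independent of $\eps$ and $q$, while the symbols $O$ and $o$ refer to $q\to0$ with $\eps$ fixed. Put $\delta=\exp(2\pi(c_0-T/q))$. Since $T>0$, we have $\delta\log(1/\delta)=o(q)$. The choice of $\delta$ ensures that
\[
qH=T+q\ell(z/\delta)\qquad\text{for }\delta\le|z|\le r_0.
\]
Let $\chi\in C_c^\infty(\{|z|<r_0\})$ equal $1$ for $|z|\le2r_0/3$, and define
\[
W=\begin{cases}F_q(z/\delta)&\text{if }|z|\le r_0/2,\\
\gamma(qH)+\chi(z)\big(v(z/\delta)-p\big)&\text{if }|z|\ge r_0/2.\end{cases}
\]
For small $q$ the two formulas agree near $|z|=r_0/2$. So $W$ is smooth on $\R^m$, and it takes values in $\mathcal N$. For large $|x|$ we have $W=\gamma(qH)$. Thus $w=\Pi\circ W$ is a block with charge $q\sigma a$.

In the inner region, \eqref{tube} gives
\[
\T W=\delta^{-2}(\T F_q)(z/\delta)+\frac{m-2}{|x'|}\,\alpha(W)\,\partial_{\operatorname{Re}z}W.
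\]
Using \eqref{gradF}, \eqref{profile} and $r_0<\eps$, we find
\begin{align*}
\int_{|z|\le r_0/2}|\tau(w)|\,dx&\le(1+C\eps)\sigma\|\T F_q\|_{L^1(\C)}+C\int_{|z|\le r_0}\Big(\frac{\delta}{(\delta+|z|)^2}+\frac q{|z|}\Big)dA\\
&\le q(\sigma\vartheta+C\eps)+o(q).
\end{align*}
In the outer region, $\tau(\gamma(qH))=q\,\Delta H\,\gamma'(qH)$ has $L^1$-norm less than $q\eps$. The other term of $W$ is supported in a fixed compact set, and by \eqref{decay} it is $O(\delta)$ in $C^2$. By \eqref{cont} it changes the $L^1$-norm of the tension by $O(\delta)$. Altogether
\[
\|\tau(w)\|_{L^1}\le q(\sigma\vartheta+C\eps)+o(q),
\]
which is less than $q\sigma$ if first $\eps$ and then $q$ are small. After rescaling, we have a block $w$ with charge $a$ and $\|\tau(w)\|_{L^1}<1$.

\emph{Step 3: uniformity.} Let $\tilde\Gamma\in C^\infty(\R^m)$ equal $\Gamma$ outside $B_1$. For a unit vector $a'\in T_{p'}N$ with $(p',a')$ close to $(p_0,a)$, put
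\[
G=p'-p_0+\tilde\Gamma\,(a'-a),\qquad w'=\Pi(w+G).
\]
Then $w'$ is a block with charge $a'$. As $(p',a')\to(p_0,a)$ we have $\|G\|_{L^\infty}+\|Q(G)\|_{L^1}\to0$. Hence $\|\D w'\|_{L^2}$ stays bounded, and $\tau(w')\to\tau(w)$ in $L^1$ by \eqref{cont}. Compactness of the unit tangent bundle gives $\theta$ and $\Lambda$.
\end{proof}

Now fix $U$ and $u_0$ as in Theorem \ref{flex}. Let $\mathcal S$ be the set of maps in $C^\infty(\overline U,N)$ which equal $u_0$ outside a compact subset of $U$.

\begin{lemma}\label{step}
There are $\kappa<1$ and $C<\infty$, depending only on $m$ and $N$, such that for all $u\in\mathcal S$ and $\eps>0$ some $\tilde u\in\mathcal S$ satisfies $\|\tilde u-u\|_{L^2(U)}\le\eps$ and
\[
\|\tau(\tilde u)\|_{L^1(U)}\le\kappa\|\tau(u)\|_{L^1(U)},\qquad\|\D(\tilde u-u)\|_{L^2(U)}^2\le C\|\tau(u)\|_{L^1(U)}.
\]
\end{lemma}
\begin{proof}
Fix a radial $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $c:=\int\psi=|B_1|/2$. Fix also $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$. By Newton's theorem, the smooth function
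\[
k=\Gamma*\psi-c(1-\chi)\Gamma
\]
has compact support in $B_1$.

We first modify $u$ near one point of $U$ at which $\tau(u)\ne0$. Take this point as the origin, and put $p=u(0)$ and $b=\tau(u)(0)$. Let $w$ be a block with charge $-cb$ from Proposition \ref{blocks}. For small $r$ define $\rho$ by $\rho^{m-2}=r^m$, so that $\rho/r\to0$ as $r\to0$. On $B_r$ set
\[
G=w(x/\rho)-p,\qquad R=(\chi(x/r)-1)G+r^2k(x/r)b,\qquad u_r=\Pi(u+R+G).
\]
The sum $R+G$ has compact support in $B_r$. The map $u+R+G$ will be seen to lie within $O(r)$ of $w(x/\rho)\in N$. Hence $u_r$, extended by $u$, belongs to $\mathcal S$.

By the expansion of $w$ at infinity, $r^{-2}G(r\,\cdot)=-c\Gamma b+O(\rho/r)$ in $C^2$ on compact subsets of $\R^m\sm\{0\}$. Therefore
\[
r^{-2}R(r\,\cdot)\to(\Gamma*\psi)\,b\qquad\text{in }C^2(\overline B_1).
\]
So, uniformly on $B_r$, the map $F=u+R$ satisfies
\[
F=p+O(r),\qquad\D F=\D u(0)+O(r),\qquad\Delta F=\Delta u(0)-\psi(x/r)b+o(1).
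\]
Since $\alpha(p)b=b$, it follows that $\T F=(1-\psi(x/r))b+o(1)$.

By scaling, $\int Q(G)=O(r^m)$ and $\int|\T(p+G)|\le\theta c|b|r^m$. Moreover $|G|\le C_wr^m|x|^{2-m}$ and $|\D G|\le C_wr^m|x|^{1-m}$, so $\int_{B_r}(|G|+|\D G|)=O(r^{m+1})$. The right hand side of \eqref{super} therefore has integral $O(r^{m+1})$ over $B_r$, and
\[
\int_{B_r}|\tau(u_r)|\le\big(|B_1|-c+\theta c\big)|b|r^m+o(r^m)=\Big(\frac{1+\theta}2+o(1)\Big)\int_{B_r}|\tau(u)|.
\]
We also have
\[
|u_r-u|\le C|R+G|,\qquad|\D(u_r-u)|\le C|\D(R+G)|+C|R+G||\D u|,
\]
with $C=C(N)$. As $G$ is bounded and $\int|\D G|^2\le\Lambda c|b|r^m$, this gives
\[
\int_{B_r}|u_r-u|^2=o(r^m),\qquad\int_{B_r}|\D(u_r-u)|^2\le C\Lambda|b|r^m+o(r^m).
\]

Consequently, on every sufficiently small ball $B$ centred at a given point of the open set $U\cap\{\tau(u)\ne0\}$, the modification satisfies
\begin{gather*}
\int_B|\tau(u_r)|\le\frac{2+\theta}3\int_B|\tau(u)|,\qquad\int_B|\D(u_r-u)|^2\le C(m,N)\int_B|\tau(u)|,\\
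\int_B|u_r-u|^2\le\eps^2\frac{|B|}{|U|}.
\end{gather*}
By Vitali's covering theorem, finitely many disjoint balls of this kind carry at least three quarters of $\int_U|\tau(u)|$. Modifying $u$ on each of them proves the lemma with $\kappa=(3+\theta)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Let $\mathcal X$ be the set of strong $W^{1,2}(U)$-limits of sequences $u_j\in\mathcal S$ with $\|\tau(u_j)\|_{L^1}\to0$. It is a closed subset of $u_0+W^{1,2}_0(U,\R^n)$, and so a complete metric space. Its elements take values in $N$. They are weakly harmonic, because strong convergence implies the $L^1$-convergence of $A(u_j)(\D u_j,\D u_j)$.

Given $u'\in\mathcal S$ and $\eps>0$, iterate Lemma \ref{step} with $2^{-j-1}\eps$ in the $j$-th step. The tension fields and the gradients of the increments decay geometrically, in $L^1$ and $L^2$ respectively. So the iterates converge to some $u''\in\mathcal X$ with
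\begin{equation}\label{approx}
\|u''-u'\|_{L^2}<\eps,\qquad\|\D(u''-u')\|_{L^2}^2\le C(m,N)\|\tau(u')\|_{L^1}.
\end{equation}
Taking $u'=u_0$, we see that it remains to prove that the maps which are of class $W^{2,1}$ on no ball are dense in $\mathcal X$.

For a ball $B\subset U$ let $V_B(u)\in[0,\infty]$ be the total variation on $B$ of the distributional Hessian of $u$. It is lower semicontinuous under $L^2$-convergence, so the sets $\{u\in\mathcal X:V_B(u)\le M\}$ are closed. We show that they have empty interior. Baire's theorem, applied with rational balls and integers $M$, then finishes the proof.

Let $u\in\mathcal X$ and $\eps>0$. Choose $u_1\in\mathcal S$ with $\|u_1-u\|_{W^{1,2}}<\eps$ and $\|\tau(u_1)\|_{L^1}<\eps$. Choose a ball $B'\subset B$ and a unit vector $e\in\R^n$ with $|\pi_{u_1}e|\ge1/2$ on $B'$. There are $h_j\in C_c^\infty(B')$ with
\[
\|h_j\|_{C^1}\to0,\qquad\|\Delta h_j\|_{L^1}\to0,\qquad\|\D^2h_j\|_{L^1}\to\infty.
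\]
Indeed, multiples of cut-off mollifications of $\Gamma$ give $h\in C_c^\infty(B_1)$ with $\|\Delta h\|_{L^1}\le1/j$ and $\|\D^2h\|_{L^1}\ge j$. Let $h_j$ be the sum of copies $r^2h((x-x_i)/r)$ on disjoint balls which fill a fixed proportion of $B'$, with $r=r(j)$ sufficiently small.

The maps $\Pi(u_1+h_je)\in\mathcal S$ converge to $u_1$ in $C^1$. By \eqref{cont} their tension fields converge to $\tau(u_1)$ in $L^1$. Their Hessians equal $d\Pi(u_1+h_je)e\,\D^2h_j+O(1)$, so $V_B$ tends to infinity along this sequence. Hence one of these maps, say $u'$, satisfies
\[
\|u'-u\|_{W^{1,2}}<\eps,\qquad\|\tau(u')\|_{L^1}<\eps,\qquad V_B(u')>M.
\]
By \eqref{approx} there is $u''\in\mathcal X$ with $\|\D(u''-u')\|_{L^2}^2\le C\eps$ which is as close to $u'$ in $L^2$ as we like. By lower semicontinuity we can arrange $V_B(u'')>M$. Since $\eps$ was arbitrary, $u$ is not an interior point.
\end{proof}

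\section{Ellipsoids and two-spheres}
\begin{proof}[Proof of Theorem \ref{counter}]
It suffices to verify (F). The first assertion then follows from Theorem \ref{flex} with constant $u_0$. The second follows by letting $\eps\to0$ in that theorem, since the resulting maps are bounded in $W^{1,2}$ and converge to $u_0$ in $L^2$.

(a) Let $D=\operatorname{diag}(\lambda_1,\dots,\lambda_4)$. The components of the tension field of a map into $N$ are
\begin{equation}\label{ell}
\tau(u)_i=\Delta u_i+\lambda_i\mu(u)u_i,\qquad\mu(u)=\frac{\la D\D u,\D u\ra}{|Du|^2}.
\end{equation}
The two-sphere $\Sigma_i=N\cap\{x_i=0\}$ is totally geodesic. So a conformal diffeomorphism $v:S^2\to\Sigma_i$ is a harmonic map into $N$, and $\mu(v)>0$. Linearise \eqref{ell} at $v$ and use $v_i=0$. We see that every Jacobi field $X$ along $v$ satisfies $-\Delta X_i=\lambda_i\mu(v)X_i$. Hence $X_i\equiv0$ unless $\lambda_i$ is an eigenvalue $t$ of the problem
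\begin{equation}\label{eigen}
-\Delta\psi=t\,\mu(v)\psi\quad\text{on }S^2.
\end{equation}

By conformal invariance we may pose this problem on $\Sigma_i$, with $v$ the inclusion. Its spectrum is discrete, does not depend on $\lambda_i$, and depends continuously on the other three parameters. So the set of $\lambda$ for which some $\lambda_i$ is an eigenvalue of the corresponding problem is closed. By Fubini's theorem it has measure zero.

For the round sphere the eigenvalues are $0,1,1,1,3,\dots$. Thus for $\lambda$ near $(1,1,1,1)$ exactly three eigenvalues, counted with multiplicity, lie in $(1/2,2)$. By \eqref{ell} they are the $\lambda_j$ with $j\ne i$, with eigenfunctions $v_j$. Therefore $\lambda$ is not exceptional if its entries are distinct and close to $1$.

Now let $\lambda$ be non-exceptional and let $\gamma$ be a unit speed geodesic. Choose $i$ with $\gamma_i\not\equiv0$. By \eqref{ell}, $\gamma_i''+\lambda_i\mu(\gamma)\gamma_i=0$, and $\mu(\gamma)$ is bounded below by a positive constant. By Sturm's theorem $\gamma_i$ has a zero $T>0$, and this zero is simple. So $\gamma(T)\in\Sigma_i$ and $\gamma_i'(T)\ne0$, whereas $X_i\equiv0$ for all Jacobi fields along $v$. This proves (F).

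(b) Let $v:S^2\to N$ be a conformal diffeomorphism, and use it to identify the two spheres. In a conformal coordinate $\zeta$ with metric $e^{2\omega}|d\zeta|^2$, the Jacobi operator sends $\xi\partial_\zeta$ to $4e^{-2\omega}\partial_\zeta(e^{2\omega}\partial_{\bar\zeta}\xi)\partial_\zeta$. Thus it is a multiple of $\bar\partial^*\bar\partial$, and Jacobi fields are holomorphic vector fields.

Away from the zeros of such a field $X$ we have $\Delta_N\log|X|=-K_N$, where $K_N$ is the Gauss curvature. So $|X|$ cannot attain a positive maximum at a point where $K_N<0$. Hence (F) holds with any $T>0$ for which $K_N(\gamma(T))<0$.

It remains to exhibit metrics of this kind. Let $g_0$ be the round metric on $S^2\subset\R^3$, and for small $s>0$ put
\[
g=e^{2\omega}g_0,\qquad\omega=\sum_{i=1}^3f(x_i),\qquad f(t)=s\sqrt{t^2+s^2/9}.
\]
The metric $g$ is real analytic, and $\|\omega\|_{C^1}\le Cs$. We have $|f'|\le s$, $f''\ge0$ and $f''(0)=3$. Also
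\[
\Delta_{g_0}f(x_i)=(1-x_i^2)f''(x_i)-2x_if'(x_i).
\]
On the set $\{x_1x_2x_3=0\}$ it follows that $\Delta_{g_0}\omega\ge3-6s>1$. So the curvature $e^{-2\omega}(1-\Delta_{g_0}\omega)$ of $g$ is negative there.

On each open octant, the function $h=|x_1|+|x_2|+|x_3|$ is linear and at least $1$. Hence $\D^2_{g_0}h=-hg_0\le-g_0$, and so $\D_g^2h\le-(1-Cs)g_0$. As $h$ is bounded, no geodesic ray of $g$ can stay in an open octant. Every ray therefore meets $\{x_1x_2x_3=0\}$, where the curvature is negative.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CK} P.~B. Callahan and S.~R. Kosaraju, \emph{A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields}, J. ACM 42 (1995), 67--90.
\bibitem{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013), 965--990.
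\bibitem{CM} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol. II, Pitman, 1982, 98--138.
\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993), 247--286.
\bibitem{DWW} Z. Dai, H. Wang and W. Wang, \emph{$W^{2,1}$ estimate for stationary harmonic maps}, arXiv:2612.14977.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009), 1417--1436.
\bibitem{FMS} A. Freire, S. M\"uller and M. Struwe, \emph{Weak compactness of wave maps and harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998), 725--754.
\bibitem{H} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge Tracts in Mathematics 150, Cambridge University Press, 2002.
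\bibitem{Hess} \emph{Hessian estimates for stationary harmonic maps}, preprint, arXiv:2612.13666.
\bibitem{KQS} Y.-T. Kang, W.-J. Qi and Z.-M. Sun, \emph{On $W^{2,1}$-regularity for Rivi\`ere's system with a local Hardy drift}, arXiv:2611.01877.
\bibitem{LS} T. Lamm and B. Sharp, \emph{Global estimates and energy identities for elliptic systems with antisymmetric potentials}, Comm. Partial Differential Equations 41 (2016), 579--608; arXiv:1404.7709.
\bibitem{LR} P. Laurain and T. Rivi\`ere, \emph{Angular energy quantization for linear elliptic systems with antisymmetric potentials and applications}, Anal. PDE 7 (2014), 1--41.
\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.
\bibitem{LinR} F.-H. Lin and T. Rivi\`ere, \emph{Energy quantization for harmonic maps}, Duke Math. J. 111 (2002), 177--193.
\bibitem{NV} A. Naber and D. Valtorta, \emph{Energy identity for stationary harmonic maps}, arXiv:2401.02242.
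\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.
\bibitem{P} T.~H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996), 595--633.
\bibitem{R95} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995), 197--226.
\bibitem{R07} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007), 1--22; arXiv:math/0603380.
\bibitem{ST} B. Sharp and P. Topping, \emph{Decay estimates for Rivi\`ere's equation, with applications to regularity and compactness}, Trans. Amer. Math. Soc. 365 (2013), 2317--2339.
\bibitem{Stein} E.~M. Stein, \emph{Note on the class $L\log L$}, Studia Math. 32 (1969), 305--310.
\bibitem{Z} D. Ziener, \emph{Nonconstant weakly harmonic maps with constant trace}, arXiv:2609.14760.
\end{thebibliography}
\end{document}
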